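\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,centering]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title{Block Structure of Entropy-Optimal Graphons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for all $p,\tau\in(0,1)$, every minimiser of the relative entropy
\[ I_p(W)=\int_0^1\int_0^1\Big(W\log\frac Wp+(1-W)\log\frac{1-W}{1-p}\Big)\d x\d y \]
among the graphons with triangle density at least $\tau$, or among those with triangle density at most $\tau$, is a step function. Thus the large deviations of the number of triangles in a dense Erd\H os--R\'enyi graph are always realised by stochastic block models with finitely many blocks. The same holds for every complete graph in place of the triangle.

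We also obtain this conclusion for all exponential random graph models built from complete graphs, and for the entropy maximisers with prescribed edge and clique density at almost all values of the constraints. For triangles, this proves the multipodality conjecture of Radin, Ren and Sadun outside a null set of constraints.
\end{abstract}

\section{Introduction}
This paper is concerned with the optimisers of the entropy
\[ S(W)=\int_0^1\int_0^1h(W(x,y))\d x\d y,\quad h(w)=-w\log w-(1-w)\log(1-w), \]
of a symmetric function $W:[0,1]^2\to[0,1]$ in the presence of non-local terms such as the triangle density
\[ t_3(W)=\int_0^1\int_0^1\int_0^1W(x,y)W(y,z)W(z,x)\d x\d y\d z. \]

Problems of this type describe large dense random graphs. Chatterjee and Varadhan~\cite{CV} showed that an Erd\H os--R\'enyi graph which is conditioned to have too many triangles is with high probability close, in the cut distance, to a minimiser of the relative entropy under a constraint on $t_3$. Analogous variational principles govern exponential random graphs~\cite{CD} and graphs with prescribed numbers of edges and triangles~\cite{RS}.

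The optimisers are in general not constant, and their structure in this case was left open in~\cite{CV}, see also~\cite{Ch,LZ}. They are expected to be step functions, which means that the vertices of the graph fall into finitely many classes with a constant edge probability between any two classes. For prescribed edge and triangle density, this is the multipodality conjecture, which goes back to the simulations of Radin, Ren and Sadun~\cite{RRS}, see also~\cite{KRRS1}. Our goal is to prove this finiteness for triangles and for all larger complete graphs.

Our variations resemble the device by which Elbau~\cite{El} characterised the weakly lower semi-continuous double integrals, and which we use for the second statement of Theorem~\ref{thMicro}. If the argument of a non-local functional is changed on a small set $A$, then the leading effect is given by a functional in which all variables but one are frozen, and the interaction on $A\times A$ is of higher order. In~\cite{El}, this interaction is an error term. In our problem, its analogue carries the decisive information. We show in Section~\ref{seOptimality} that the first variation yields a fixed point equation for the rows $W(x,\cdot)$, and that the second variation forces the integral operator with the kernel
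\[ -\log(1-W(x,y)) \]
to have only finitely many positive eigenvalues.

In Section~\ref{seComplex}, we use these two facts to embed the rows into a locally finite-dimensional analytic subset of a complex Hilbert space. If there were infinitely many rows, this set would have an unbounded part of positive dimension, and we rule this out in Section~\ref{seFinite} by a growth estimate. In Section~\ref{seApplications}, we deduce that every optimiser is a step function for the upper and the lower tail problem of every complete graph (Theorem~\ref{thTails}) and for all exponential models built from complete graphs (Theorem~\ref{thExponential}). For prescribed edge and clique density, we get the same for every edge density and almost every clique density, and for triangles at all interior points above the Erd\H os--R\'enyi curve (Theorem~\ref{thMicro}). We do not treat the remaining null set, and we give no bound for the number of steps.

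The closest earlier result is due to Kenyon, Radin, Ren and Sadun~\cite{KRRS1}, who proved finiteness for constraints on stars, where the densities depend only on the degree function. For triangles and larger cliques, it was to our knowledge only known in special parameter ranges, in which the optimisers can be identified. These include the ranges where they are constant~\cite{CD,CV,LZ,Zh}, neighbourhoods of parts of the Erd\H os--R\'enyi curve~\cite{KRRS2,NRS}, and constraints on or near the boundary of the feasible region~\cite{RS,RS2}. That second variations restrict the support of a minimiser is familiar from energies of measures~\cite{BGMPV,Bj,FS}, where it has recently been combined with finite-rank arguments to prove discreteness~\cite{Pa}.

\section{Definition of the Functionals}
We write $X=[0,1]$ and equip $X$ with the Lebesgue measure. The norms of $L^2(X;\C)$ and of $L^1(X\times X)$ are denoted by $\|\cdot\|$ and $\|\cdot\|_1$. Inner products are linear in the first argument, and $a^\pm=\max\{\pm a,0\}$ for $a\in\R$.

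\begin{definition}
A graphon is a symmetric, measurable function $W:X\times X\to[0,1]$. Its rows are the functions $W_x=W(x,\cdot)$. We call $W$ a step function if $X$ has a finite partition into measurable sets $X_i$ such that $W$ is almost everywhere constant on each of the sets $X_i\times X_j$.
\end{definition}

Kernels on any other nonatomic standard probability space are regarded as graphons by means of an isomorphism with $X$. For $r\ge2$, the density of the complete graph on $r$ vertices is
\[ t_r(W)=\int_{X^r}\prod_{1\le i<j\le r}W(x_i,x_j)\d x. \]
Exchanging the factors one at a time, we see that
\begin{equation}\label{eqLipschitz}
|t_r(V)-t_r(W)|\le\binom r2\|V-W\|_1.
\end{equation}
The relative entropy with respect to $p\in(0,1)$ can be written as
\begin{equation}\label{eqRelativeEntropy}
I_p(W)=-S(W)-t_2(W)\log p-(1-t_2(W))\log(1-p).
\end{equation}

Given a graphon $W$, we define for $f,g\in L^2(X;\C)$ the kernels $k_2(f,g)=1$ and
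\[ k_r(f,g)=\int_{X^{r-2}}\Big(\prod_{i=1}^{r-2}f(z_i)\overline{g(z_i)}\Big)\,\omega_r(z)\d z,\quad\omega_r(z)=\prod_{1\le i<j\le r-2}W(z_i,z_j),\quad r\ge3. \]
So $k_r(f,g)$ is the inner product of $f^{\otimes(r-2)}$ and $g^{\otimes(r-2)}$ in $L^2(X^{r-2},\omega_r)$, and
\begin{equation}\label{eqBoundK}
|k_r(f,g)|\le(\|f\|\|g\|)^{r-2}.
\end{equation}
For triangles, $k_3$ is just the inner product of $L^2(X;\C)$.

We denote by $\Sigma\subset L^2(X)$ the support of the image of the Lebesgue measure under $x\mapsto W_x$. Almost every row lies in $\Sigma$, and a continuous function on $\Sigma\times\Sigma$ which vanishes at $(W_x,W_y)$ for almost all $(x,y)$ vanishes identically.

The property which all our optimisers will turn out to share is the following.

\begin{definition}\label{deCritical}
We call a graphon $W$ critical of finite index if there are $r\ge2$ and $b_2,\ldots,b_r\in\R$ such that, with $P=\sum_{s=2}^rb_sk_s$,
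\begin{equation}\label{eqFixedPoint}
W(x,y)=\frac{e^{P(W_x,W_y)}}{1+e^{P(W_x,W_y)}}\quad\text{for almost all}\quad(x,y)\in X\times X,
\end{equation}
and if the integral operator on $L^2(X)$ with the kernel
\begin{equation}\label{eqKernel}
K(x,y)=-\log(1-W(x,y))=\log\big(1+e^{P(W_x,W_y)}\big)
\end{equation}
has only finitely many positive eigenvalues, counted with multiplicity.
\end{definition}

By~\eqref{eqBoundK}, such a graphon is bounded away from $0$ and $1$. In particular, $K$ is bounded, and so are its eigenfunctions for non-zero eigenvalues.

\section{Optimality Conditions}\label{seOptimality}
Since $h$ is not differentiable at $0$ and $1$, we first need a criterion which keeps an optimiser away from these values.

\begin{lemma}\label{thInterior}
Let $W$ be a graphon for which there are $L,\eta\in(0,\infty)$ such that
\begin{equation}\label{eqCalm}
S(V)\le S(W)+L\|V-W\|_1\quad\text{for all graphons $V$ with}\quad\|V-W\|_1\le\eta.
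\end{equation}
Then there is a $\delta>0$ with $\delta\le W\le1-\delta$ almost everywhere.
\end{lemma}
\begin{proof}
We pick $0<\delta<\min\{\eta,\frac12\}$ with $h'(\delta)>L$ and let $V$ be the truncation of $W$ to $[\delta,1-\delta]$. The concavity and the symmetry of $h$ give $S(V)\ge S(W)+h'(\delta)\|V-W\|_1$. Hence $V=W$ almost everywhere.
\end{proof}

We now vary a graphon in two ways: we perturb its values, and we overwrite the rows on a small set with copies of other rows. Up to a relabelling of $X$, the second operation is a small change of the measure on $X$, and it is convenient to perform it in this form.

\begin{proposition}\label{thOptimality}
A graphon $W$ is critical of finite index in each of the following cases:
\begin{enumerate}
\item[(i)] $W$ maximises $S+\sum_{s=2}^r\beta_st_s$ among all graphons for some $\beta_2,\ldots,\beta_r\in\R$.
\item[(ii)] $W$ is bounded away from $0$ and $1$, and there is an $r\ge3$ such that $W$ maximises $S$ among all graphons $V$ with $t_2(V)=t_2(W)$ and $t_r(V)=t_r(W)$.
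\end{enumerate}
\end{proposition}
\begin{proof}
By~\eqref{eqLipschitz} and Lemma~\ref{thInterior}, $W$ is also in case (i) bounded away from $0$ and $1$. We may assume that $W$ is not constant, since otherwise the claim is obvious.

We consider the Banach space of all pairs $(D,\varphi)$, where $D\in L^\infty(X\times X)$ is symmetric and $\varphi\in L^\infty(X)$ has mean zero. For small $(D,\varphi)$, the kernel $W+D$ on the probability space $(X,(1+\varphi)\d x)$ is a graphon. Its entropy and its densities are the smooth functions
\begin{align*}
\tilde S(D,\varphi)&=\int_X\int_Xh\big((W+D)(x,y)\big)(1+\varphi(x))(1+\varphi(y))\d x\d y,\\
\tilde t_s(D,\varphi)&=\int_{X^s}\prod_{i<j}(W+D)(x_i,x_j)\prod_{i=1}^s(1+\varphi(x_i))\d x.
\end{align*}
For $\mathcal L=\tilde S+\sum_s\beta_s\tilde t_s$ and $P=\sum_s\binom s2\beta_sk_s$, we compute
\begin{align}
\frac{\mathrm d}{\mathrm d\vartheta}\Big|_{\vartheta=0}\mathcal L(\vartheta D,0)&=\int_X\int_X\big(h'(W(x,y))+P(W_x,W_y)\big)D(x,y)\d x\d y,\label{eqFirstVariation}\\
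\frac12\frac{\mathrm d^2}{\mathrm d\vartheta^2}\Big|_{\vartheta=0}\mathcal L(0,\vartheta\varphi)&=\int_X\int_X\big(h(W(x,y))+W(x,y)P(W_x,W_y)\big)\varphi(x)\varphi(y)\d x\d y.\label{eqSecondVariation}
\end{align}
In~\eqref{eqSecondVariation}, we used that any two vertices of a complete graph are adjacent. If~\eqref{eqFirstVariation} vanishes for all $D$, then~\eqref{eqFixedPoint} holds, because $h'(w)=\log\frac{1-w}w$. Moreover, the identity $h(w)-wh'(w)=-\log(1-w)$ then shows that the kernel in~\eqref{eqSecondVariation} is $K$.

In case (i), the origin is a local maximum of $\mathcal L$. So~\eqref{eqFirstVariation} vanishes and~\eqref{eqSecondVariation} is non-positive for all bounded $\varphi$ with mean zero. Therefore, $K$ has at most one positive eigenvalue.

In case (ii), we first observe that $k_r(W_x,W_y)$ is not almost everywhere constant. Otherwise, $k_r$ would be constant on $\Sigma\times\Sigma$, so that $f^{\otimes(r-2)}=g^{\otimes(r-2)}$ for all $f,g\in\Sigma$, as $\omega_r>0$. Since $f$ and $g$ are positive, this gives $f=g$, and $W$ would be constant. Consequently, the derivative of $(\tilde t_2,\tilde t_r)$ at the origin maps onto $\R^2$. By the Lagrange multiplier rule, there are $\beta_2,\beta_r\in\R$ such that $\mathcal L=\tilde S+\beta_2\tilde t_2+\beta_r\tilde t_r$ is stationary at the origin and its second derivative is non-positive on the kernel of the derivative of $(\tilde t_2,\tilde t_r)$. Thus~\eqref{eqFirstVariation} vanishes, and~\eqref{eqSecondVariation} is non-positive on a subspace of $L^\infty(X)$ of codimension at most three. So $K$ has at most three positive eigenvalues.
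\end{proof}

\section{Complexification of the Rows}\label{seComplex}
In this section, we fix a graphon $W$ which is critical of finite index, together with its kernel $P$. The finiteness of the index allows us to write $K$ as an indefinite inner product with a finite-dimensional positive part.

\begin{lemma}\label{thFeatures}
There exist a separable complex Hilbert space $H$ with norm $|\cdot|$, an orthogonal projection $\rho$ of finite rank on $H$, and a bounded, measurable map $X\to H$, $x\mapsto F_x$, such that the Hermitian form
\[ [u,v]=2\langle\rho u,\rho v\rangle-\langle u,v\rangle \]
fulfils $[F_x,F_y]=K(x,y)$ almost everywhere. Moreover, there is a bounded, measurable map $q:X\to\rho(H)$ with
\begin{equation}\label{eqPositivePart}
\rho F_x=\int_X[F_x,F_y]\,q(y)\d y\quad\text{for almost all}\quad x\in X.
\end{equation}
\end{lemma}
\begin{proof}
Let $\kappa_1,\ldots,\kappa_N$ be the positive eigenvalues of $K$, and let $e_1,\ldots,e_N$ be corresponding real orthonormal eigenfunctions. We set $q=(\kappa_i^{-1/2}e_i)_{i=1}^N$ and define the bounded, continuous functions
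\[ \varrho(f)=\int_X\log\big(1+e^{P(f,W_y)}\big)q(y)\d y,\quad j(f,g)=\langle\varrho(f),\varrho(g)\rangle-\log\big(1+e^{P(f,g)}\big) \]
of $f,g\in\Sigma$. Then $\varrho(W_x)=(\kappa_i^{1/2}e_i(x))_{i=1}^N$ almost everywhere, so $j(W_x,W_y)$ is the kernel of a positive semidefinite operator. We test this operator with linear combinations of normalised characteristic functions of sets $\{x:\|W_x-f\|<\eta\}$, $f\in\Sigma$, and let $\eta\to0$. This shows that $j$ is a positive semidefinite kernel on $\Sigma$.

Hence $j(f,g)=\langle J(f),J(g)\rangle$ for a bounded, continuous map $J$ from $\Sigma$ into a separable complex Hilbert space $H_0$. We take $H=\C^N\oplus H_0$, the projection $\rho$ onto $\C^N$, and $F_x=(\varrho(W_x),J(W_x))$, with $F_x=0$ on the null set where $W_x\notin\Sigma$.
\end{proof}

Note that $|[u,v]|\le|u||v|$. To every $u\in H$ we now assign the complex row
\begin{equation}\label{eqRow}
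f_u(y)=1-e^{-[u,F_y]},\quad y\in X.
\end{equation}
The map $u\mapsto f_u$ is holomorphic from $H$ into $L^\infty(X;\C)$, and by~\eqref{eqKernel}, we have $f_{F_x}=W_x$ for almost all $x\in X$.

\begin{definition}
We denote by $Y\subset H$ the support of the image of the Lebesgue measure under $x\mapsto F_x$, and by $Z\supset Y$ the set of common zeros of all holomorphic functions $H\to\C$ which vanish on $Y$.
\end{definition}

Both sets are closed, and $Y$ is bounded. The relations between the true rows carry over to $Z$, in the spirit of Calabi's continuation of kernel identities~\cite{Ca}.

\begin{lemma}\label{thIdentities}
There is a constant $C$ such that we have for all $u,v\in Z$
\begin{gather}
e^{[u,v]}=1+e^{P(f_u,f_v)},\label{eqExponential}\\
|u|\le C\int_X|[u,F_y]|\d y.\label{eqCoercive}
\end{gather}
\end{lemma}
\begin{proof}
The function $\Theta(u,v)=e^{[u,v]}-1-e^{P(f_u,f_v)}$ is continuous on $H\times H$, holomorphic in $u$, and satisfies $\Theta(v,u)=\overline{\Theta(u,v)}$. By~\eqref{eqKernel}, it vanishes at $(F_x,F_y)$ for almost all $(x,y)$, hence on $Y\times Y$. Applying the definition of $Z$ first in one and then in the other variable, we get~\eqref{eqExponential}.

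In the same way, the linear identity~\eqref{eqPositivePart} extends to $\rho u=\int_X[u,F_y]q(y)\d y$ for $u\in Z$. Since $[u,u]$ and $P(f_u,f_u)$ are real, \eqref{eqExponential} implies $[u,u]>0$, that is, $|u|^2<2|\rho u|^2$. This proves~\eqref{eqCoercive}.
\end{proof}

Zero sets of holomorphic functions on a Hilbert space can be very irregular. The set $Z$, however, behaves like an analytic set in finite dimensions.

\begin{proposition}\label{thAnalytic}
The set $Z$ has the following properties:
\begin{enumerate}
\item[(i)] Every bounded, closed subset of $Z$ is compact.
\item[(ii)] Every point of $Z$ has an open neighbourhood $U\subset H$ such that $Z\cap U$ is an analytic subset of a finite-dimensional complex submanifold of $U$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (i), it suffices to show that a sequence $(u_i)_{i\in\N}\subset Z$ which converges weakly to some $u\in H$ is a Cauchy sequence. We have $\rho u_i\to\rho u$ and, by dominated convergence, $\|f_{u_i}-f_u\|\to0$. So~\eqref{eqExponential} gives
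\[ \Re[u_i,u_j]=\log\big|1+e^{P(f_{u_i},f_{u_j})}\big|\to\log\big(1+e^{P(f_u,f_u)}\big)\quad\text{as}\quad i,j\to\infty, \]
where $i=j$ is allowed. Therefore,
\[ |u_i-u_j|^2=2|\rho u_i-\rho u_j|^2-[u_i,u_i]-[u_j,u_j]+2\Re[u_i,u_j]\to0. \]

For (ii), let $u_0\in Z$, and let $\Lambda$ and $\Lambda'$ be the maps which Lemma~\ref{thFactorisation} provides near $f_{u_0}$. For $u,v\in Z$ close to $u_0$, the difference $[u,v]-\langle\Lambda(f_u),\Lambda'(f_v)\rangle$ lies in $2\pi\mathrm i\mathbb Z$ by~\eqref{eqExponential}. It is continuous and is real at $(u_0,u_0)$. Hence it vanishes for all $u,v\in Z\cap U$ if $U$ is a small neighbourhood of $u_0$.

We set $\Psi(u)=(\rho u,\Lambda(f_u),\Lambda'(f_u))$ for $u\in U$. For finitely many $u_i\in Z\cap U$ and $c_i\in\C$, we then obtain
\[ \Big|\sum_ic_iu_i\Big|^2=2\Big|\sum_ic_i\rho u_i\Big|^2-\Big\langle\sum_ic_i\Lambda(f_{u_i}),\sum_ic_i\Lambda'(f_{u_i})\Big\rangle\le2\Big|\sum_ic_i\Psi(u_i)\Big|^2. \]
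So there is a bounded linear operator $B$ with
\[ u=B\Psi(u)\quad\text{for all}\quad u\in Z\cap U. \]

The derivative of $u\mapsto f_u$ at $u_0$ maps $w\in H$ to the function $y\mapsto e^{-[u_0,F_y]}[w,F_y]$. By dominated convergence, it is a compact operator into $L^2(X;\C)$. As $\rho$ has finite rank, $\Psi'(u_0)$ is compact, and $\mathrm{id}-B\Psi'(u_0)$ is a Fredholm operator. Let $\Pi_0$ be the orthogonal projection onto its range. By the implicit function theorem, the solutions of $\Pi_0(u-B\Psi(u))=0$ near $u_0$ form a finite-dimensional complex submanifold. Near $u_0$, the set $Z$ lies in this manifold and is the common zero set of a family of holomorphic functions on it. Such a set is analytic, see e.g.~\cite{Chi}.
\end{proof}

We will use the standard fact that every non-isolated point of a finite-dimensional analytic set is the centre $\gamma(0)$ of a non-constant holomorphic map $\gamma$ from the unit disc into the set, see again~\cite{Chi}. It yields a maximum principle on $Z$, and by duality a Jensen measure, compare~\cite{Ga}. Here, we call a continuous function $g:H\to\R$ plurisubharmonic if $g\circ\gamma$ is subharmonic for every holomorphic map $\gamma$ from the unit disc into $H$.

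\begin{corollary}\label{thJensen}
Let $u_0$ be a non-isolated point of $Z$. Then there exists for every $R>|u_0|$ a probability measure $\nu_R$ on the compact set $Z_R=\{u\in Z:|u|=R\}$ such that
\[ g(u_0)\le\int_{Z_R}g\d\nu_R\quad\text{for all plurisubharmonic functions}\quad g:H\to\R. \]
\end{corollary}
\begin{proof}
The set $Z'$ of all non-isolated points $u$ of $Z$ with $|u|\le R$ is compact. Let $g$ be plurisubharmonic, let $\eta>0$, and let $u_1$ maximise $g+\eta|\cdot|^2$ on $Z'$. Suppose that $|u_1|<R$, and choose a non-constant holomorphic disc $\gamma$ in $Z$ with $\gamma(0)=u_1$. It maps small circles around the origin into $Z'$. On such a circle, the mean value of $g\circ\gamma$ is at least $g(u_1)$, and the mean value of $|\gamma|^2$ is by Parseval's identity strictly greater than $|u_1|^2$. This is a contradiction, so $u_1\in Z_R$. Letting $\eta\to0$, we find $g(u_0)\le\max_{Z_R}g$.

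Thus, the convex cone of all functions $(g-g(u_0))|_{Z_R}$ does not meet the open convex cone of the strictly negative functions in $C(Z_R)$. The theorems of Hahn--Banach and Riesz provide a probability measure which is non-negative on the first cone.
\end{proof}

\section{Finiteness of the Number of Rows}\label{seFinite}
We can now prove the central result. As in Borel's approach to Picard's theorem, we compare the growth of the terms in the exponential identity~\eqref{eqExponential}. On average over $Z_R$, the identity allows $P(f_u,f_v)$ to grow only polynomially in $R$. On the other hand, the rows $f_u$ must often be of superpolynomial size, and they do not have enough room to be almost orthogonal.

\begin{theorem}\label{thMain}
Every graphon which is critical of finite index is a step function.
\end{theorem}
\begin{proof}
Let $W$ be such a graphon. If $b_s=0$ for all $s\ge3$, then $W$ is constant. So we may assume that $r\ge3$ and $b_r\ne0$, and we set $n=r-2$. We use the notation of Section~\ref{seComplex}.

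Since $W(x,y)=1-e^{-[F_x,F_y]}$ and $F_x\in Y$ almost everywhere, it is enough to show that $Y$ is finite. Suppose that it is not. As $Y$ is compact by Proposition~\ref{thAnalytic}, it then has an accumulation point $u_0$. Let $\nu=\nu_R$ be the measure from Corollary~\ref{thJensen}. In the following, $R$ is sufficiently large, and $c$ and $C$ denote positive constants which do not depend on $R$.

We use the superharmonic function $G$ from Lemma~\ref{thKolmogorov}. If $\lambda:H\to\C$ is holomorphic or antiholomorphic, then $-G\circ\lambda$ is plurisubharmonic, and therefore
\begin{equation}\label{eqMeanValue}
\int_{Z_R}G(\lambda(u))\d\nu(u)\le G(\lambda(u_0)).
\end{equation}

\medskip
We begin with an upper bound for $P$. The function $\lambda(u,v)=[u,v]-P(f_u,f_v)$ is holomorphic in $u$ and antiholomorphic in $v$. Applying~\eqref{eqMeanValue} twice, we get
\[ \int_{Z_R}\int_{Z_R}G(\lambda(u,v))\d\nu(u)\d\nu(v)\le G(\lambda(u_0,u_0)). \]
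For $u,v\in Z_R$, identity~\eqref{eqExponential} reads $e^{-\lambda(u,v)}=1-e^{-[u,v]}$, which implies $(\Re\lambda(u,v))^-\le R^2+1$. With the lower bound~\eqref{eqBoundsG} for $G$ and with $|P(f_u,f_v)|\le|\lambda(u,v)|+R^2$, it follows that
\begin{equation}\label{eqUpper}
\int_{Z_R}\int_{Z_R}|P(f_u,f_v)|^{1/2}\d\nu(u)\d\nu(v)\le CR^2.
\end{equation}

\medskip
Next, we show that many rows are large. For $y\in X$, we apply~\eqref{eqMeanValue} to $\lambda(u)=[u,F_y]$. By~\eqref{eqRow}, we have $(\Re\lambda(u))^-\le\log(1+|f_u(y)|)$. We insert~\eqref{eqBoundsG}, integrate over $y$, and use the concavity of the logarithm to obtain
\[ \int_{Z_R}\int_X|[u,F_y]|^{1/2}\d y\d\nu(u)\le C+\sqrt2\int_{Z_R}\log(1+\|f_u\|)\d\nu(u). \]
For $u\in Z_R$, we have $|[u,F_y]|\le CR$, so that~\eqref{eqCoercive} gives
\[ \int_X|[u,F_y]|^{1/2}\d y\ge(CR)^{-1/2}\int_X|[u,F_y]|\d y\ge cR^{1/2}. \]
Hence, the mean value of $\log(1+\|f_u\|)$ with respect to $\nu$ is at least $cR^{1/2}$, while this function is at most $CR$ on $Z_R$. We conclude that
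\begin{equation}\label{eqLargeRows}
\nu(E)\ge cR^{-1/2},\quad\text{where}\quad E=\big\{u\in Z_R:\|f_u\|\ge\exp(R^{1/4})\big\}.
\end{equation}

\medskip
We now approximate these rows in a space whose dimension is polynomial in $R$. By Proposition~\ref{thAnalytic}, the compact set $Y$ is covered by finitely many Lipschitz images of a ball in $\R^m$, for some $m\in\N$. So it can be partitioned into at most $CR^m$ Borel sets of diameter at most $\frac1{10R}$. Their preimages under $y\mapsto F_y$ partition $X$ up to a null set. Let $\Pi$ be the orthogonal projection of $L^2(X;\C)$ onto the space $\mathcal T$ of the functions which are constant on each of these cells.

If $u\in Z_R$ and if $y$ and $y'$ lie in the same cell, then $|[u,F_y-F_{y'}]|\le\frac1{10}$, and thus
\[ |f_u(y)-f_u(y')|\le(e^{1/10}-1)|1-f_u(y)|\le\tfrac18|1-f_u(y)|. \]
Therefore $\|f_u-\Pi f_u\|\le\frac18(1+\|f_u\|)$, and in particular $\|\Pi f_u\|\ge\frac12\|f_u\|$ for $u\in E$.

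The weight $\omega_r$ satisfies $c\le\omega_r\le1$. In the Hilbert space $L^2(X^n,\omega_r)$, we consider the vectors $\xi_u=\|f_u\|^{-n}f_u^{\otimes n}$, $u\in E$, which have norm at most one, and the orthogonal projection $Q$ onto the subspace $\omega_r^{-1}\mathcal T^{\otimes n}$, whose dimension is at most $CR^{mn}$. The element $\omega_r^{-1}(\Pi f_u)^{\otimes n}$ of this subspace has norm at most $C\|\Pi f_u\|^n$, and its inner product with $f_u^{\otimes n}$ is $\|\Pi f_u\|^{2n}$. So the norm of $Q\xi_u$ is at least $c$ for all $u\in E$.

We argue as in the proof of the Welch bound~\cite{We}. The positive operator $M=\int_E\langle\cdot,\xi_u\rangle\xi_u\d\nu(u)$ fulfils $\operatorname{tr}(QM)\ge c\,\nu(E)$. The Cauchy--Schwarz inequality for the Hilbert--Schmidt inner product and~\eqref{eqLargeRows} thus yield
\[ \int_E\int_E|\langle\xi_u,\xi_v\rangle|^2\d\nu(u)\d\nu(v)=\operatorname{tr}(M^2)\ge\frac{(\operatorname{tr}(QM))^2}{\operatorname{tr}Q}\ge cR^{-mn-1}\ge2R^{-2a}, \]
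where $a=mn+1$. Since the integrand is at most one, the set
\[ E'=\{(u,v)\in E\times E:|\langle\xi_u,\xi_v\rangle|\ge R^{-a}\} \]
has measure $(\nu\otimes\nu)(E')\ge R^{-2a}$.

\medskip
Finally, let $(u,v)\in E'$ and $\ell=\|f_u\|\|f_v\|\ge\exp(2R^{1/4})$. Then $k_r(f_u,f_v)=\ell^n\langle\xi_u,\xi_v\rangle$, and estimating the other terms of $P$ with~\eqref{eqBoundK}, we get
\[ |P(f_u,f_v)|\ge|b_r|R^{-a}\ell^n-C\ell^{n-1}\ge\exp(R^{1/4}). \]
So the left-hand side of~\eqref{eqUpper} is at least $R^{-2a}\exp(\frac12R^{1/4})$, which is impossible for large $R$. Hence $Y$ is finite.
\end{proof}

The fixed point equation~\eqref{eqFixedPoint} alone would not be sufficient for this conclusion, not even for triangles.

\begin{example}
We maximise $S+\beta t_3$ among the graphons of the form $W(x,y)=w(x\cdot y)$ on the unit sphere of $\R^3$ with its normalised surface measure. Such a kernel has eigenvalues $\lambda_l$ of multiplicity $2l+1$, which depend weakly-star continuously on $w$ and satisfy $\sum_l(2l+1)\lambda_l^2\le1$. So the series $t_3(W)=\sum_l(2l+1)\lambda_l^3$ converges uniformly in $w$, and $t_3$ is weakly-star continuous. Since $S$ is concave, it is weakly-star upper semi-continuous, and a maximiser $W$ exists.

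The truncation in the proof of Lemma~\ref{thInterior} preserves the rotational invariance, and $k_3(W_x,W_y)$ is rotationally invariant as well. Therefore,~\eqref{eqFirstVariation} shows that $W$ solves~\eqref{eqFixedPoint} with $P=3\beta k_3$. In particular, $W$ has a continuous representative.

The graphon which equals $\frac12$ for $x\cdot y<-\frac12$ and $0$ otherwise has no triangles and has the entropy $\frac14\log2$, whereas $\max_{w\in[0,1]}(h(w)+\beta w^3)\to0$ as $\beta\to-\infty$. So for very negative $\beta$, the maximiser $W$ is continuous and not constant, and thus it is not a step function.
\end{example}

\section{Optimal Graphons}\label{seApplications}
It remains to apply Theorem~\ref{thMain} to the three variational problems from the introduction. The exponential models of~\cite{CD} are directly covered by Proposition~\ref{thOptimality}(i).

\begin{theorem}\label{thExponential}
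Let $r\ge2$ and $\beta_2,\ldots,\beta_r\in\R$. Then every graphon which maximises $S+\sum_{s=2}^r\beta_st_s$ is a step function.
\end{theorem}

For the constrained problems, we have to verify condition~\eqref{eqCalm}. We do this by showing that a small violation of the constraint can be repaired at a proportional cost.

\begin{theorem}\label{thTails}
Let $p,\tau\in(0,1)$ and $r\ge3$. Then every minimiser of $I_p$ among the graphons with $t_r\ge\tau$, and every minimiser of $I_p$ among the graphons with $t_r\le\tau$, is a step function.
\end{theorem}
\begin{proof}
Let $W$ be a minimiser. By~\eqref{eqRelativeEntropy}, it maximises $S$ among the graphons with the same values of $t_2$ and $t_r$. In view of Lemma~\ref{thInterior}, Proposition~\ref{thOptimality}(ii), and Theorem~\ref{thMain}, we only need to prove~\eqref{eqCalm}. By~\eqref{eqLipschitz} and~\eqref{eqRelativeEntropy}, this follows if
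\begin{equation}\label{eqRepair}
I_p(W)\le I_p(V)+Cd
\end{equation}
holds with a fixed constant $C$ whenever $V$ violates the constraint by a sufficiently small amount $d>0$. Let $C_p$ be the maximum of the integrand of $I_p$, which is a non-negative, convex function on $[0,1]$.

For the lower tail, we have $t_r(V)=\tau+d$. With $\vartheta=\frac d\tau$, the graphon $(1-\vartheta)V$ is admissible, since $(1-\vartheta)(\tau+d)\le\tau$. By convexity, $I_p((1-\vartheta)V)\le I_p(V)+C_p\vartheta$, which proves~\eqref{eqRepair}.

For the upper tail, we have $t_r(V)=\tau-d$, and we may assume that $d\le\frac\tau2$. Let $g_i$ be the product of those factors $V(x_j,x_l)$, $1\le j<l\le r$, which do not involve $x_i$. Then $\prod_{j<l}V(x_j,x_l)\le\prod_{i=1}^rg_i^{1/(r-1)}$, and the Loomis--Whitney inequality $\int\prod_ig_i^{1/(r-1)}\le\prod_i(\int g_i)^{1/(r-1)}$ gives $t_r(V)\le t_{r-1}(V)^{r/(r-1)}$. Hence
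\[ t_{r-1}(V)-t_r(V)\ge\gamma,\quad\text{where}\quad\gamma=\min_{t\in[\tau/2,\tau]}\big(t^{(r-1)/r}-t\big)>0. \]
Let $V_\vartheta$ be a rescaled copy of $V$ on $[0,1-\vartheta]^2$, extended by the value $1$. Then $I_p(V_\vartheta)\le I_p(V)+2C_p\vartheta$ and
\[ t_r(V_\vartheta)\ge(1-\vartheta)^rt_r(V)+r\vartheta(1-\vartheta)^{r-1}t_{r-1}(V)\ge\tau-d+r\gamma\vartheta-r^2\vartheta^2. \]
For $\vartheta=\frac d\gamma$ and small $d$, the graphon $V_\vartheta$ is thus admissible, and~\eqref{eqRepair} follows.
\end{proof}

Lastly, we prescribe both the edge and the clique density. The proof of the second statement below tests the frozen functional with arbitrary rows, as is done in~\cite{El} for double integrals.

\begin{theorem}\label{thMicro}
Let $\varepsilon\in(0,1)$ and $r\ge3$. Then, for almost every $\tau$, every graphon which maximises $S$ under the constraints $t_2=\varepsilon$ and $t_r=\tau$ is a step function. For $r=3$, this holds in addition for every $\tau\in(\varepsilon^3,\varepsilon^{3/2})$.
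\end{theorem}
\begin{proof}
The values of $\tau$ for which the constraints can be met form an interval. Let $s(\tau)$ be the corresponding supremum of $S$. Among the graphons with $t_2=\varepsilon$, the constant one has the largest entropy, so the concave functional $S$ does not decrease along a segment leading to it. By the intermediate value theorem, $s$ is therefore non-decreasing to the left and non-increasing to the right of $\varepsilon^{r(r-1)/2}$. In particular, $s$ is differentiable almost everywhere.

Furthermore, every graphon $V$ can be turned into a graphon $V'$ with $t_2(V')=\varepsilon$ by forming a convex combination with the constant $0$ or $1$, where the constant has a weight of at most $|t_2(V)-\varepsilon|/\min\{\varepsilon,1-\varepsilon\}$. By concavity, we then have
\begin{equation}\label{eqEdgeCorrection}
\|V'-V\|_1\le C|t_2(V)-\varepsilon|\quad\text{and}\quad S(V)\le S(V')+C|t_2(V)-\varepsilon|.
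\end{equation}

Now let $W$ be a maximiser. As before, it suffices to prove~\eqref{eqCalm}. So let $V$ be a graphon for which $d=\|V-W\|_1$ is small. If $\tau$ is an interior point at which $s$ is differentiable, then~\eqref{eqLipschitz} and~\eqref{eqEdgeCorrection} give
\[ S(V)\le s(t_r(V'))+Cd\le s(\tau)+C'd=S(W)+C'd. \]
This proves the first statement.

\medskip
For the second statement, let $r=3$ and $\varepsilon^3<\tau<\varepsilon^{3/2}$. We define for measurable functions $f:X\to[0,1]$
\[ a(f)=2\Big(\int_Xf\d y-\varepsilon\Big),\quad b(f)=3\Big(\int_X\int_Xf(y)W(y,z)f(z)\d y\d z-\tau\Big). \]
Suppose first that a finite convex combination $\sum_im_i(a(f_i),b(f_i))$ equals $(0,b_0)$ with $b_0>0$. We give $X$ the mass $1-\vartheta$ and adjoin new sets $A_i$ of mass $\vartheta m_i$. We extend $V$ to a graphon $V_\vartheta$ by using the row $f_i$ on $A_i\times X$ and the value $0$ between new points. Then $S(V_\vartheta)\ge S(V)-2\vartheta$,
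\[ t_2(V_\vartheta)=\varepsilon+O(d+\vartheta^2),\quad\text{and}\quad t_3(V_\vartheta)=\tau+b_0\vartheta+O(d+\vartheta^2). \]
Choosing $\vartheta=C_1d$ with a large constant $C_1$, we get $t_3(V_\vartheta')\ge\tau$ for small $d$. By the monotonicity of $s$, this implies $S(V_\vartheta')\le S(W)$, and~\eqref{eqCalm} follows with~\eqref{eqEdgeCorrection}.

We show that such a convex combination always exists. Otherwise, since $a$ takes both signs, the separation theorem in $\R^2$ provides a $\kappa\in\R$ such that the frozen functional $\Phi=b-\kappa a$ is non-positive. Because $\int_X\Phi(W_x)\d x=0$, almost every row maximises $\Phi$. Now, we have for all $f,g:X\to[0,1]$ the identities
\[ \int_0^1\Phi(\chi_{\{f>t\}})\d t-\Phi(f)=3\int_X\int_XW(y,z)\big(\min\{f(y),f(z)\}-f(y)f(z)\big)\d y\d z \]
and
\begin{multline*}
\Phi(\max\{f,g\})+\Phi(\min\{f,g\})-\Phi(f)-\Phi(g)\\
=6\int_X\int_XW(y,z)(f-g)^+(y)(g-f)^+(z)\d y\d z.
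\end{multline*}
If $f$ and $g$ maximise $\Phi$, then both non-negative integrands on the right-hand sides vanish almost everywhere.

The open segment between the constant $\varepsilon$ and the characteristic function of $[0,\sqrt\varepsilon]^2$ contains an admissible graphon, so $S(W)>0$. Hence $\Gamma=\{0<W<1\}$ has positive measure. By the Cauchy--Schwarz inequality, so has the set of all $(x,x',y,y')$ with $\{x,x'\}\times\{y,y'\}\subset\Gamma$. For almost all of these points, the first identity with $f=W_x$ and with $f=W_y$ gives $W(y,y')=W(x,x')=0$. But then, for $f=W_x$ and $g=W_y$, the second integrand has at $(y',x')$ the value $W(y',x')W(x,y')W(y,x')>0$. By Fubini's theorem, this is a contradiction.
\end{proof}

We point out that the restriction to complete graphs entered in two places. For other graphs, the non-adjacent pairs of vertices add further terms to~\eqref{eqSecondVariation}, and the leading part of $P$ need not be definite. We leave this case open.

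\appendix

\section{Two Auxiliary Results}
The first lemma was needed for the local structure of the set $Z$.

\begin{lemma}\label{thFactorisation}
Let $W$ be a graphon, let $P=\sum_{s=2}^rb_sk_s$ have real coefficients, and let $f_0\in L^2(X;\C)$. Then there are holomorphic maps $\Lambda$ and $\Lambda'$ from a neighbourhood of $f_0$ into a Hilbert space such that $\langle\Lambda(f_0),\Lambda'(f_0)\rangle$ is real and
\[ e^{\langle\Lambda(f),\Lambda'(g)\rangle}=1+e^{P(f,g)} \]
for all $f$ and $g$ in this neighbourhood.
\end{lemma}
\begin{proof}
We have $P(f,g)=\langle v(f),Tv(g)\rangle$, where $v(f)=(f^{\otimes(s-2)})_{s=2}^r$ takes values in $\C\oplus\bigoplus_{s=3}^rL^2(X^{s-2},\omega_s)$ and where the self-adjoint operator $T$ multiplies the component with index $s$ by $b_s$. We write $v_0=v(f_0)$ and $\alpha(f)=\langle v(f)-v_0,Tv_0\rangle$ and define
\[ A(f)=\big(v(f)-v_0,\,4\alpha(f),\,\tfrac14\big),\quad A'(g)=\big(T(v(g)-v_0),\,\tfrac14,\,4\alpha(g)\big). \]
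Then $\langle A(f),A'(g)\rangle=P(f,g)-P(f_0,f_0)$, and both maps have norm less than $\frac12$ near $f_0$.

Since $P(f_0,f_0)$ is real, the Taylor series $\sum_jc_j\zeta^j$ of $\log(1+e^{P(f_0,f_0)+\zeta})$ has real coefficients and a radius of convergence of at least $\pi$. In particular, the coefficients are bounded, and the maps $\Lambda(f)=(A(f)^{\otimes j})_{j\ge0}$ and $\Lambda'(g)=(c_jA'(g)^{\otimes j})_{j\ge0}$ have the required properties.
\end{proof}

The second lemma lets us control the modulus of a holomorphic function in the mean by a one-sided bound for its real part. It is a variant of the classical argument for Kolmogorov's inequality on conjugate functions.

\begin{lemma}\label{thKolmogorov}
The function $G:\C\to\R$,
\[ G(a+\mathrm ib)=\Re\sqrt{1+|a|+\mathrm ib}-a^-,\quad a,b\in\R, \]
where we take the principal square root, is superharmonic and fulfils
\begin{equation}\label{eqBoundsG}
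G(\zeta)\ge\frac{|\zeta|^{1/2}}{\sqrt2}-(\Re\zeta)^-\quad\text{for all}\quad\zeta\in\C.
\end{equation}
\end{lemma}
\begin{proof}
The function $G$ is continuous. It equals $\Re\sqrt{1+\zeta}$ in the right half-plane and $\Re(\sqrt{1-\zeta}+\zeta)$ in the left half-plane, and it is thus harmonic in both of them. At a point $\mathrm ib$, its derivative with respect to $a$ is $\mu(b)=\frac12\Re\big((1+\mathrm ib)^{-1/2}\big)\le\frac12$ from the right and $1-\mu(b)\ge\frac12$ from the left. So the distributional Laplacian of $G$ is non-positive. Inequality~\eqref{eqBoundsG} holds because $\Re\sqrt w\ge(|w|/2)^{1/2}$ whenever $\Re w\ge0$.
\end{proof}

\end{document}
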